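\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}[theorem]{Invariant}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\INS}{\mbox{\sc Insert}}
\newcommand{\DEL}{\mbox{\sc Delete}}
\newcommand{\CONN}{\mbox{\sc Conn?}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\Patrascu}{P\v{a}tra\c{s}cu}

\begin{document}
\title{Worst Case Deterministic Dynamic Connectivity\\ with Logarithmic Insertion Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic, linear space data structure for dynamic connectivity that handles edge insertions and queries in $O(\log n)$ worst case time and edge deletions in $2^{O(\sqrt{\log n})}$ worst case time. For logarithmic word size the insertion time is optimal up to an $O(\log\log n)$ factor. The earlier deterministic structures with subpolynomial worst case deletions guarantee only $n^{o(1)}$ time per insertion.

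With $w$-bit words our deletion time is also at most $2^{O(1+\log n/\log w)}\log^5 n$. Thus \emph{every} operation takes deterministic polylogarithmic worst case time once $w\ge n^{1/\log\log n}$. The previous word-parallel bound, due to Kejlberg-Rasmussen, Kopelowitz, Pettie, and Thorup (\emph{ESA}, 2016), was $O(\sqrt{n\log^5 w/w})$.
\end{abstract}

\section{Introduction}

In the \emph{dynamic connectivity} problem we store an undirected graph $G=(V,E)$ on $n$ fixed vertices and serve an online sequence of the following operations.

\begin{description}[noitemsep]
\item[$\INS(u,v)$ : ] Add the edge $(u,v)$ to $G$.
\item[$\DEL(u,v)$ : ] Remove the edge $(u,v)$ from $G$.
\item[$\CONN(u,v)$ : ] Report whether some path of $G$ joins $u$ to $v$.
\end{description}

Deterministic worst case bounds for this problem have improved slowly. Frederickson~\cite{Fre85} obtained update time $O(\sqrt m)$ on $m$-edge graphs, and sparsification~\cite{EGIN97} lowered this to $O(\sqrt n)$. Kejlberg-Rasmussen, Kopelowitz, Pettie, and Thorup~\cite{KKPT16} exploited the parallelism of $w$-bit words to reach
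\[
O\left(\min\left\{\sqrt{\frac{n(\log\log n)^2}{\log n}},\ \sqrt{\frac{n\log^5 w}{w}}\right\}\right)
\]
with constant query time. Chuzhoy, Gao, Li, Nanongkai, Peng, and Saranurak~\cite{CGLNPS20} then achieved $n^{o(1)}$ by derandomizing the algorithm of~\cite{NSW17}. Other structures with bounds of this form appear in~\cite{GRST21,MP25}. These three structures pass newly inserted edges through static routines that take almost linear, rather than near linear, time. Their bounds are therefore superpolylogarithmic even for insertions. Eppstein et al.~\cite{EGIN97} did show how to make insertions very fast, but with a deletion time polynomial in $n$.

Polylogarithmic bounds are known if one accepts \emph{amortization}~\cite{HK99,HLT01,WN13,HHKPT23} or \emph{randomization}. Kapron, King, and Mountjoy~\cite{KKM13} gave a Monte Carlo structure with polylogarithmic worst case time; see also~\cite{GKKT15}. Meierhans and Probst Gutenberg~\cite{MP25} gave a Las Vegas structure. Recently Meierhans, Probst Gutenberg, and Yeh~\cite{MPY26} gave one whose only use of randomness is in static expander decomposition. They list a deterministic polylogarithmic bound as a major open question.

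The cell probe lower bounds, for $w=\Theta(\log n)$, are much smaller. Some operation must take $\Omega(\log n)$ time~\cite{PD06}. Two further bounds hold even if there are no deletions. Worst case insertion time $t$ forces query time $\Omega(\log n/\log t)$~\cite{KST02}, and if $t=o(\log n/\log\log n)$ then the query time is $n^{1-o(1)}$~\cite{PT11}. Table~\ref{table:prior} in the appendix collects the worst case upper bounds.

\subsection{New Results}

We work in the model of~\cite{KKPT16}: a RAM with word size $w=\Omega(\log n)$ that can add, subtract, compare, shift, and perform bitwise operations. Multiplication is not needed. Logarithms are base 2, and $\hat m\le n^2$ is an upper bound on the number of edges present at any one time.

\begin{theorem}\label{thm:main}
There is a deterministic dynamic connectivity structure in which $\INS$ and $\CONN$ take $O(\log n)$ worst case time and $\DEL$ takes worst case time
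\[
2^{O(1+\lambda)}\log^5 n,\qquad\text{where}\quad \lambda=\min\left\{\sqrt{\log n},\ \frac{\log n}{\log w}\right\}.
\]
It maintains an explicit spanning forest, occupies $O(n+\hat m)$ words, and is initialized on the empty graph in $O(n+\hat m)$ time. For any $2\le k\le n$, the query time can be lowered to $O(\log_k n)$ by adding $O(k\log_k n)$ to the time of each update.
\end{theorem}

The theorem improves on earlier work in two respects. First, at every word size the insertion time drops from $n^{o(1)}$ to $O(\log n)$ while deletions remain subpolynomial. For $w=\Theta(\log n)$ this is within an $O(\log\log n)$ factor of what is possible with no deletions at all~\cite{PT11}. For any insertion time $t$ with $\log^{1+\epsilon}n\le t\le n$, the choice $k=\ceil{t/\log n}$ gives the optimal query time $O(\log n/\log t)$. This includes constant query time at $t=n^\epsilon$.

Second, word-level parallelism now reduces the \emph{exponent} of the update time, whereas in~\cite{KKPT16} it saves a factor of about $\sqrt w$. All operations take polylogarithmic time when $w\ge n^{1/\log\log n}$, and $O(\log^5 n)$ time when $w\ge n^\epsilon$. The bound of~\cite{KKPT16} becomes polylogarithmic only when $w\ge n/\log^{O(1)}n$.

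We do not obtain polylogarithmic deletions for $w=\Theta(\log n)$, and that problem remains open. Theorem~\ref{thm:reduction} reduces it to a static question about perfect matchings on a line.

Several ingredients come from earlier work. Euler tour trees are due to Henzinger and King~\cite{HK99}, and cutting tours into chunks of bounded mass follows~\cite{KKPT16}. Our overall strategy is that of Meierhans and Probst Gutenberg~\cite{MP25}: an edge is set aside while a low congestion certificate shows it to be redundant, and it is treated as newly inserted when the certificate is damaged. The schedule of rebuilds is a form of the logarithmic method~\cite{BS80,OvL81}. Our certificates are relatives of short cycle decompositions~\cite{CGPSSW18,LSY19,PY19}, and we close walks one digit at a time in the manner of Blum, Kalai, and Wasserman~\cite{BKW03}. Sorting in packed words is from Albers and Hagerup~\cite{AH97}. What we add is a way to build certificates in $O(\sqrt{\log n})$ time per edge, or $O(1)$ time per edge with long words, and a way to maintain all their inputs with a single dynamic tree.

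\paragraph{Organization.}
Section~\ref{sect:highlevel} defines the certificates, which we call guard systems, and shows how they locate replacement edges. Section~\ref{sect:structure} gives the data structure. Section~\ref{sect:guards} constructs guard systems for any word size, and Section~\ref{sect:speedup} constructs better ones for long words.

\section{The High Level Algorithm}\label{sect:highlevel}

We maintain a forest $F$ with one spanning tree for each component of $G$. There are $n$ \emph{vertex tokens} and $2(n-1)$ \emph{arc tokens}. An edge of $F$ owns two arc tokens, one for each orientation, for as long as it is in $F$. The other arc tokens are \emph{free}. A \emph{tour} of a tree lists its tokens in the order of a closed walk that uses each of them once, where a vertex token counts as a loop. The \emph{layout} is a single list made of one tour for each tree, followed by the free tokens. The \emph{rank} of a token is its position in the layout. An \emph{exchange with $p$ pieces} is a permutation of the ranks that cuts them into $p$ intervals and rearranges the intervals, keeping the order inside each.

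\begin{lemma}\label{lem:layout}
In $O(\log n)$ worst case time we can find the rank of a token, test whether two vertices are in the same tree, link two trees by an edge, or cut a tree edge. A link or cut changes the ranks by an exchange with $O(1)$ pieces, which is found in the same time.
\end{lemma}

\begin{proof}
Keep the layout in a balanced tree that supports splitting and concatenation. Mark the first token of each tour and every free token, and let each node count the tokens and the marks below it. This gives ranks and tour boundaries. Linking the tours $AuA'$ and $BvB'$ by the edge $(u,v)$ produces $Au\,(u,v)\,vB'B\,(v,u)\,A'$, using two free tokens. Cutting $(u,v)$ in $A\,(u,v)\,B\,(v,u)\,A'$ produces $AA'$ and $B$ and frees two tokens. In both cases $O(1)$ intervals are moved.
\end{proof}

\subsection{Ticks, Records, and Blocks}

The structure has its own clock, which advances in \emph{ticks} $1,2,\ldots$. An insertion takes one tick. A deletion takes many ticks and changes the graph in the first of them. \emph{Time $t$} is the moment just after tick $t$, and $\rank_t$ denotes ranks at that time.

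When a non-tree edge is inserted we \emph{open a record} for it. The record is \emph{closed} when the edge is deleted, enters $F$, or is \emph{renewed}. To renew a non-tree edge is to close its record and open a new one. A closed record stays closed.

\begin{invariant}\label{inv:forest}
At every time, the trees of $F$ span the components of $G$. An edge leaves $F$ only when it is deleted from $G$. Each non-tree edge has exactly one open record, and no other record is open.
\end{invariant}

A \emph{block} is an interval of ticks $B=(\tau-\ell,\tau]$ whose length $\ell$ is a power of two dividing $\tau$. Consider the records that were opened during $B$ and are still open at time $\tau$. Each has two \emph{ends}, and the end at $u$ of a record for $(u,v)$ gets the key $(\rank_\tau(u),v)$. These keys are distinct. The \emph{summary} of $B$ consists of these ends, sorted by key, together with the exchange that takes $\rank_{\tau-\ell}$ to $\rank_\tau$.

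\subsection{Diagrams and Guard Systems}

A \emph{diagram} with $s$ chords is a multigraph on the \emph{points} $0,\ldots,2s-1$. Its edges are the \emph{gaps} $\{p,p+1\}$ and $s$ \emph{chords} that form a perfect matching. We call gaps and chords \emph{elements}. The summary of a block $B$ defines a diagram $H_B$ whose points are the sorted ends and whose chords are the records. Each point of $H_B$ stands for a vertex of $G$.

\begin{definition}\label{def:guard}
A \emph{guard system} for a diagram consists of a set $R$ of chords, called the \emph{residue}, and a set $N(x)$ of chords for each element $x$. Write $N(X)=\bigcup_{x\in X}N(x)$. We require that for every set $X$ of elements and every chord $e\notin X$, the ends of $e$ are joined by a path that avoids $X$ and has all its chords in $R\cup N(X)$.

The system is \emph{complete} if $R=\emptyset$. It has \emph{cost} $c$ if each $N(x)$ can be listed, possibly with repetitions, in at most $c$ steps.
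\end{definition}

The path may be $e$ itself. Thus letting every $N(x)$ contain all chords gives the \emph{trivial} complete system, of cost $O(s)$.

\subsection{Finding a Replacement Edge}

Let $B$ end at time $\tau$. A gap of $H_B$ \emph{covers} the tokens whose ranks at time $\tau$ lie strictly between the ranks of its two ends. Suppose an edge $f$ is deleted after time $\tau$. We define $\hit_B(f)$ to contain the chord of $H_B$ with the same two vertices as $f$, if there is one, and the gaps that cover an arc token owned by $f$. Hence $|\hit_B(f)|\le 3$. Let $X_B$ be the union of the sets $\hit_B(f)$ over all deletions since time $\tau$.

\begin{invariant}\label{inv:active}
Between operations there is a set of \emph{active} blocks that partition an interval $(\theta',\theta]$ of past ticks, and every open record was opened after time $\theta'$. Each active block $B$ has a complete guard system $N_B$ for $H_B$, and all records in $N_B(X_B)$ are closed.
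\end{invariant}

Records opened after time $\theta$ are called \emph{fresh}. A \emph{replacement} for a tree edge $f$ is an edge of $G-f$ that joins two different trees of $F-f$.

\begin{lemma}\label{lem:replacement}
Suppose Invariants~\ref{inv:forest} and~\ref{inv:active} hold and a tree edge $f$ is about to be deleted. If $f$ has a replacement, then it has one whose open record is fresh or lies in $N_B(\hit_B(f))$ for an active block $B$.
\end{lemma}

\begin{proof}
Among the open records of replacements, let $e$ be one that was opened last. If $e$ is fresh we are done. Otherwise it was opened in an active block $B$, which ends at some time $\tau$, and it is a chord of $H_B$. Put $X=X_B\cup\hit_B(f)$. The edge of $e$ has been present since time $\tau$ and is not $f$, so $e\notin X$. By Definition~\ref{def:guard} a simple path $Q$ joins the ends of $e$, avoids $X$, and has all its chords in $N_B(X)$.

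Take any gap on $Q$. It lies on the cycle $Q+e$, so some chord has one end on each side of it. The edge of this chord was present at time $\tau$, so its two vertices were then in the same tour. Tours are contiguous in the layout. Hence the tokens covered by the gap form a walk, possibly empty, between the vertices of its two ends in the forest of time $\tau$. The gap is not in $X$, so no edge of this walk has been deleted or equals $f$. By Invariant~\ref{inv:forest} the whole walk lies in $F-f$.

The ends of $Q$ are in different trees of $F-f$, so some \emph{chord} $g$ of $Q$ joins different trees. Since $g\notin X$, its edge is still present and is not $f$, and is therefore a replacement. If $g$ were closed, this edge would have been renewed after time $\tau$, contrary to the choice of $e$. So $g$ is open, and Invariant~\ref{inv:active} gives $g\notin N_B(X_B)$. It follows that $g\in N_B(\hit_B(f))$.
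\end{proof}

\section{The Dynamic Connectivity Structure}\label{sect:structure}

Let $M$ be the least power of two that is at least $\max\{n,\hat m\}$. In this section we prove the following reduction.

\begin{theorem}\label{thm:reduction}
Let $\beta\ge1$ be an integer and let $c\ge\log n$, with $2^\beta c\le\sqrt n$. Suppose that for every diagram with $1\le s\le 3M$ chords, a complete guard system of cost $c$ can be built deterministically in $O(\alpha s)$ time and $O(s)$ space. Put $I=(1+\alpha/\beta)\log n$. Then a spanning forest can be maintained deterministically in $O(M)$ space, after $O(M)$ initialization, with worst case times $O(\log n)$ for $\CONN$, $O(I)$ for $\INS$, and $O(2^\beta c\,I\log n)$ for $\DEL$.
\end{theorem}

Let $h$ be the least power of two exceeding $\log M$. Let $D=\Theta(2^\beta ch)$ be a power of two, with a sufficiently large hidden constant. We may assume that $n$ is large enough that $D<M$. Every deletion will take exactly $D$ ticks. Every tick will open at most three records and perform at most one cut and one link.

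Each edge occupies one of $M$ \emph{slots}, found from its endpoints through a balanced search tree. The slot points to the edge's arc tokens or to its open record. A record stores its slot and, once closed, its closing time. The records and exchanges of the last $8M$ ticks are kept in a circular array. No older tick is ever consulted, so times can be stored in $O(\log n)$ bits.

\subsection{Computing Summaries}

We store an exchange as two arrays of its pieces, one in source order and one in target order, with cross pointers. It can be evaluated or inverted at one rank by binary search.

\begin{lemma}\label{lem:summary}
The summary of a block of length $\ell\ge2$ has size $O(\ell)$ and can be computed from the summaries of its two halves in $O(\ell)$ time.
\end{lemma}

\begin{proof}
Let the halves have exchanges $\pi_1$ and $\pi_2$, with $p_1$ and $p_2$ pieces. Merging the target order of $\pi_1$ with the source order of $\pi_2$ cuts the ranks into at most $p_1+p_2$ intervals. These give the pieces of $\pi_2\pi_1$, so by induction there are $O(\ell)$ pieces. Each piece of $\pi_1$ is a consecutive run of these intervals. Reading the runs in the source order of $\pi_1$ gives the source order of $\pi_2\pi_1$. The target order is obtained from $\pi_2$ in the same way.

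Next split the sorted ends of the first half according to the source pieces of $\pi_2$. Shift the ranks in each part and concatenate the parts in target order. The result is sorted by the ranks at the end $\tau$ of the block. Discard the ends of records closed by time $\tau$, and merge the rest with the list of the second half.
\end{proof}

We compute the summaries of all blocks of length less than $M$. A block of length 1 is summarized during its own tick, using Lemma~\ref{lem:layout}. For $\ell\ge2$, the work for $(\tau-\ell,\tau]$ is spread evenly over the ticks $(\tau+\ell/2,\tau+\ell]$. By induction both halves are ready when it starts, and events after time $\tau$ do not affect its result. Each length costs $O(1)$ time per tick, for a total of $O(\log n)$.

\subsection{Tiers}

Guard systems are built only for some block lengths. Let $\ell_j=\min\{2^{\beta j}D,M\}$ and let $J$ be the first index with $\ell_J=M$. Then $J\le h$ and $J=O((\log n)/\beta)$. For $0\le j<J$, \emph{tier $j$} consists of the blocks of length $\ell_j$. At time $t$ define, for $0\le j\le J$,
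\[
\theta_j=\max\{0,\ \ell_j(\lfloor t/\ell_j\rfloor-3)\}.
\]
These numbers never decrease with $t$. They satisfy $\theta_J\le\cdots\le\theta_0$ and $t-\theta_j<4\ell_j$.

A block of tier $j$ is \emph{stored} if it is contained in $(\theta_{j+1},t]$, and it is \emph{active} if it is contained in $(\theta_{j+1},\theta_j]$. The active blocks partition $(\theta_J,\theta_0]$, which is the interval in Invariant~\ref{inv:active}. Each tier has fewer than $4\cdot2^\beta$ stored blocks, and there are at most $12D$ fresh records.

Let $B=(\tau-\ell,\tau]$ belong to a tier. The \emph{note} for $B$ of a later deletion of $f=(u,v)$ consists of the name $v$ and the ranks at time $\tau$ of $u$ and of the arc tokens of $f$, if it has any. Given the note, $\hit_B(f)$ is found by at most three binary searches in the summary of $B$. After it ends, $B$ goes through three phases.
\begin{description}[noitemsep]
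\item[Ticks {$(\tau,\tau+\ell]$} : ] Its summary is completed, as above.
\item[Ticks {$(\tau+\ell,\tau+2\ell]$} : ] The diagram $H_B$ is formed and a complete guard system $N_B$ is built. The two ends of each record are paired through a scratch array of size $3\ell$. This takes $O(1+\alpha)$ time per tick. From time $\tau+2\ell$ on, $B$ is \emph{armed}.
\item[Ticks {$(\tau+2\ell,\tau+3\ell]$} : ] The deletions made in ticks $(\tau,\tau+2\ell]$ have left their notes in a queue at $B$. We \emph{replay} them: for each such $f$ we list $N_B(\hit_B(f))$ and renew the edge of every listed record that is still open.
\end{description}

A \emph{replay step} is one instruction or one renewal. Tier $j$ is given one replay step in each tick $t\equiv j\pmod h$, so the third phase of $B$ receives $\ell/h$ steps. Deletions are at least $D$ ticks apart, so the queue holds at most $2\ell/D$ notes. Each needs $O(c+\log n)=O(c)$ steps. By the choice of $D$ the replay finishes within its phase. Since $B$ cannot be active before time $\tau+3\ell$, every active block has finished all three phases.

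\subsection{Performing the Operations}

\paragraph{Performing tick $t$.}
First carry out the action, if any, requested by the current operation. Second, if slot $t\bmod M$ holds a non-tree edge, renew it. Third, perform the replay step of tier $t\bmod h$, if there is one. Each of these three parts opens at most one record. Finally, summarize the block $(t-1,t]$ and advance all summaries and guard systems under construction.

\paragraph{Performing $\INS(u,v)$.}
Run one tick, with the following action. Give the edge a slot. If $u$ and $v$ are in different trees then link them, and otherwise open a record.

\paragraph{Performing $\DEL(u,v)$.}
Let $f=(u,v)$ and let $t$ be the current time.
\begin{enumerate}
\item Find the ranks of $u$ and of the arc tokens of $f$. Carry them backward in time by inverting the exchanges of the ticks $t,t-1,\ldots,\theta_0+1$, and then those of the active blocks from newest to oldest. This visits the end of every stored block. Indeed, a stored block of tier $j$ ends at a multiple of $\ell_j$ in $(\theta_{j+1},t]$, and that interval is traversed in blocks whose lengths divide $\ell_j$. We thus obtain the note of $f$ for every stored block.
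\item At each stored block that is not armed, put the note in the queue. At each armed stored block $B$, list $N_B(\hit_B(f))$. Let $C$ be the list of open records found. Then $|C|\le 3c\cdot4\cdot2^\beta h<D$.
\item Run one tick, whose action removes $f$. If $f$ is a non-tree edge, close its record. If it is a tree edge, cut it and test the edges of all records in $C$ and of all open fresh records. If some of them join two different trees, link one such edge and close its record.
\item Run $D-1$ more ticks. Each takes the next record from $C$, if any remains, and renews its edge if the record is still open.
\end{enumerate}

\paragraph{Performing $\CONN(u,v)$.} Test whether $u$ and $v$ are in the same tree, by Lemma~\ref{lem:layout}.

\subsection{Correctness and Running Time}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We argue by induction on the operations. Insertions clearly preserve Invariant~\ref{inv:forest}. Deletions preserve it by Lemma~\ref{lem:replacement}, since active blocks are stored and armed.

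Consider Invariant~\ref{inv:active}. Every slot is visited once in $M$ consecutive ticks. So at time $t$ every open record was opened after time $\max\{0,t-M\}\ge\theta_J$. Now let $B$ be active at the end of an operation, and let $f$ be any deletion made after the end of $B$. The block was stored when this deletion began. If it was armed, then all records of $N_B(\hit_B(f))$ were closed by the end of Step~4. If not, the note was queued and those records were closed by the end of the replay. Thus the invariant holds.

A tick spends $O(\log n)$ time on renewals and summaries and $O((1+\alpha)J)$ time on guard systems. This is $O(I)$ in total, which bounds the time of an insertion. Steps~1 and~2 of a deletion take $O(D+2^\beta h(c+\log n))=O(D)$ time. The tests in Step~3 take $O(D\log n)$ time, and the $D$ ticks take $O(DI)=O(2^\beta c\,I\log n)$.

The stored blocks of tier $j$ have total length less than $4\ell_{j+1}$, so they occupy $O(\ell_{j+1})$ words. Any other summary is discarded once the summary of the enclosing block of twice the length is complete, so only $O(1)$ of each length exist at once. The total space is $O(M)$. It is divided in advance into buffers of fixed sizes, which are reused cyclically. Initialization builds the layout of $n$ isolated vertices and the empty slots, in $O(M)$ time.
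\end{proof}

\section{Constructing Guard Systems}\label{sect:guards}

\subsection{Removing the Residue}

Let $(R,N)$ be a guard system for a diagram $H$. The chords of $R$, with their ends in the same order, form a smaller diagram $H'$. Each gap of $H'$ corresponds to a path of gaps of $H$, and these paths share no gap. Let $\psi$ map each gap on such a path to the corresponding gap of $H'$, and each chord of $R$ to itself. On other elements $\psi$ is undefined.

\begin{lemma}\label{lem:compose}
Let $(R',N')$ be a guard system for $H'$. Then the sets $N(x)\cup N'(\psi(x))$, with the second term omitted where $\psi$ is undefined, form a guard system for $H$ with residue $R'$.
\end{lemma}

\begin{proof}
Given $X$ and a chord $e\notin X$, take the path provided by $(R,N)$. A chord $g\in R$ on this path is not in $X$, hence not in $\psi(X)$. So its ends are joined in $H'$ by a path that avoids $\psi(X)$ and has its chords in $R'\cup N'(\psi(X))$. Expanding the gaps of this path gives a path of $H$ that avoids $X$. Substitute such a path for every $g$.
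\end{proof}

We apply the lemma repeatedly. Each diagram in the resulting sequence stores $\psi$ as an array, together with the original names of its chords. The cost of the final system is then at most a constant times the sum of the individual costs.

\subsection{Closing Walks One Digit at a Time}

\begin{lemma}\label{lem:digits}
For a diagram with $s\le n^{O(1)}$ chords, a complete guard system of cost $2^{O(\sqrt{\log 2s})}$ can be built in $O(s\sqrt{\log 2s})$ time and $O(s)$ space.
\end{lemma}

\begin{proof}
It suffices to meet these bounds with a residue of at most $s/2$ chords. We then apply Lemma~\ref{lem:compose} $O(\log 2s)$ times, and the times and spaces form geometric series.

Let $L=\ceil{\sqrt{\log 2s}}$, $K=2^L$, and $\Delta=2^{2L+3}$. If $2s<\Delta$ we use the trivial system. Otherwise we cut the points into $q=\ceil{2s/\Delta}\le4s/\Delta$ \emph{chunks} of $\Delta$ consecutive points, the last possibly shorter. Since $q\le K^L$, the index of a chunk can be written with $L$ digits in base $K$, numbered $0,\ldots,L-1$. We view the chords as edges of a multigraph on the chunks. Let $\tail(e)$ be the chunk containing the left end of $e$.

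\paragraph{The walks.}
We define sets of chords $E_0\supseteq\cdots\supseteq E_L$. Each $e\in E_i$ has a walk $\omega_i(e)$ of $2^i$ chords from $\tail(e)$ to a chunk $\head_i(e)$ that agrees with $\tail(e)$ in digits $0,\ldots,i-1$. The set $E_0$ contains all chords, and $\omega_0(e)=e$.

For $i<L$, divide $E_i$ into at most $qK$ \emph{groups} according to $\head_i(e)$ and digit $i$ of $\tail(e)$. Order each group arbitrarily. Let $E_{i+1}$ be the set of chords that are not last in their group, and let $\nu_i(e)$ be the successor of $e\in E_{i+1}$. Define
\[
\omega_{i+1}(e)=\omega_i(e)\text{ followed by the reverse of }\omega_i(\nu_i(e)).
\]
Then $\head_{i+1}(e)=\tail(\nu_i(e))$. The tails of $e$ and $\nu_i(e)$ agree with their common head in the digits below $i$, and with each other in digit $i$, as required. In particular every walk $\omega_L(e)$ is closed.

\paragraph{The guard system.}
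The residue $R$ consists of all chords on the walks $\omega_i(e)$ with $i<L$ and $e$ last in its group. Thus
\[
|R|\le \sum_{i<L}qK2^i\le \frac{4s}{\Delta}\cdot 2^{2L}=\frac s2 .
\]
For a chord $g$, let $N(g)$ consist of all chords on all walks $\omega_i(e)$, $0\le i\le L$, that contain $g$. Note that $g\in N(g)$. For a gap $x$ inside a chunk, let $N(x)$ be the union of $N(g)$ over the chords $g$ with an end in that chunk. For a gap between two chunks, let $N(x)=\emptyset$.

\paragraph{Correctness.}
Fix a set $X$ of elements. Call a chunk \emph{broken} if a gap inside it belongs to $X$. Call a chord \emph{bad} if it is in $X$ or has an end in a broken chunk, and \emph{good} otherwise. Every bad chord $g$ satisfies $N(g)\subseteq N(X)$. So a bad chord outside $X$ lies in $N(X)$ and serves as its own path.

Let $A$ be the set of good chords in $R\cup N(X)$. We claim that if all chords of $\omega_i(e)$ are good, then $A$ connects $\tail(e)$ to $\head_i(e)$ in the multigraph on chunks. We use downward induction on $i$ and, within a group, induction from last to first. For $i=L$ the two chunks are equal. For $i<L$ there are three cases.
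\begin{itemize}[noitemsep]
\item If $e$ is last in its group, all chords of $\omega_i(e)$ are in $R$, hence in $A$.
\item If $\omega_i(\nu_i(e))$ contains a bad chord $g$, then so does $\omega_{i+1}(e)$. All chords of $\omega_i(e)$ are then in $N(g)$, hence in $A$.
\item Otherwise the inductive hypothesis applies to both $\omega_{i+1}(e)$ and $\omega_i(\nu_i(e))$. So $A$ connects $\tail(e)$ to $\tail(\nu_i(e))$, and connects the latter to $\head_i(\nu_i(e))=\head_i(e)$.
\end{itemize}
Apply the claim with $i=0$ to a good chord $e$. Every chunk on the resulting path contains an end of a good chord, so it is not broken. We can therefore cross it using gaps outside $X$. This gives the path required by Definition~\ref{def:guard}.

\paragraph{Representation.}
The walks are determined by the partial injections $\nu_i$ and are not stored. Even storing every $\nu_i$ would take $\Theta(sL)$ words, so we store them in a relative form. For $i\ge1$, the chords $e$ and $\nu_i(e)$ have the same $\head_i$. This means that $\nu_{i-1}(e)$ and $\nu_{i-1}(\nu_i(e))$ have the same tail. Hence the partial injection
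\[
\rho_i=\nu_{i-1}\circ\nu_i\circ\nu_{i-1}^{-1}
\]
preserves tails. Name each chord by its left end. A value of $\rho_i$ or $\rho_i^{-1}$ is then an offset within a known chunk, or ``undefined,'' and takes $O(L)$ bits. We store $\nu_0^{\pm1}$ and all the $\rho_i^{\pm1}$. This takes $O(\log 2s+L^2)$ bits, or $O(1)$ words, per chord.

The domain of $\nu_{i-1}$ is $E_i$, which contains the domain and range of $\nu_i$. Therefore $\nu_i^{\pm1}=\nu_{i-1}^{-1}\circ\rho_i^{\pm1}\circ\nu_{i-1}$. So $\nu_i^{\pm1}$ can be evaluated recursively in $O(2^i)$ time, and $\omega_i(e)$ can be listed in $O((i+1)2^i)$ time.

\paragraph{Time and cost.}
Round $i$ is a bucket sort with $qK\le s$ buckets. It needs explicit arrays only for $\nu_{i-1}$ and $\nu_i$, and takes $O(s)$ time. Listing the walks that make up $R$ takes $O(qKL2^L)=O(sL)$ time. So the construction takes $O(sL)$ time and $O(s)$ space.

The walk $\omega_i(e)$ is used as a half of at most two walks, namely $\omega_{i+1}(e)$ and $\omega_{i+1}(\nu_i^{-1}(e))$. Starting from $\omega_0(g)$ we can thus enumerate the fewer than $2^{L+1}$ walks that contain $g$, and list $N(g)$ in $O(L4^L)$ time. For a gap this is repeated at most $\Delta$ times. The cost is $2^{O(L)}$.
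\end{proof}

Apply Theorem~\ref{thm:reduction} with $\alpha=\beta=\ceil{\sqrt{\log n}}$ and $c=2^{O(\sqrt{\log n})}$. At any word size, this gives insertion time $O(\log n)$ and deletion time $2^{O(\sqrt{\log n})}$.

\section{Speeding Up Deletions with Long Words}\label{sect:speedup}

Using fewer digits would shorten the walks of Lemma~\ref{lem:digits}. However, it would require larger chunks, and the loss of one gap disturbs every chord in its chunk. In this section we do without chunks. We obtain many choices at each point by starting from \emph{all} non-backtracking walks of a suitable length. This takes superlinear work, but the work is parallel and can be done inside packed words.

\subsection{A Parallel Construction}

We use the theorem of Goldberg and Spencer~\cite{GS89} that a maximal independent set of a graph with $n'$ vertices and $m'$ edges can be found deterministically in $O(\log^4 n')$ time on an EREW PRAM with $O(n'+m')$ processors.

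\begin{lemma}\label{lem:parallel}
Let $s\ge2$, let $1\le L\le\log 2s$ be an integer, and put $K=2^{\ceil{(\log 2s)/L}}$ and $W=K2^L\log 2s$. Every diagram with $s$ chords has a complete guard system with $|N(x)|=O(4^L\log^3 s)$ for all $x$. A deterministic CREW PRAM with $O(\log s)$-bit cells and $sW^{O(1)}$ processors can write out all the sets $N(x)$ in $W^{O(1)}$ steps. The hidden constants do not depend on $L$.
\end{lemma}

\begin{proof}
Define $r$ by $2^r=4K2^L$ and put $\Lambda=(2r+1)2^L$. Then $r=O(\log s)$. We first show that if $s\ge2\Lambda^2$, we can find $s/(2\Lambda^2)$ edge-disjoint cycles in the diagram.

\paragraph{Segments and chains.}
Add one extra edge between the first and last points. This gives a loopless 3-regular multigraph. A walk is \emph{non-backtracking} if it never uses the same edge twice in a row. A \emph{segment} is a directed non-backtracking walk of $2r+1$ edges. There are $6s4^r$ segments, and each edge lies on at most $2(2r+1)4^r$ of them. The \emph{stub} at either end of a segment is the walk formed by the $r$ edges nearest that end, read from that end. A given stub belongs to at most $\mu=2^{r+2}$ segments, namely $2^{r+1}$ for each choice of end.

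An \emph{$i$-chain} is a walk made by concatenating $2^i$ segments, each traversed in either direction, such that
\begin{enumerate}[noitemsep,label=(\alph*)]
\item the two stubs that meet at each of the $2^i-1$ junctions are different, and
\item the first and last points agree in their base $K$ digits $0,\ldots,i-1$.
\end{enumerate}
For $i=0,\ldots,L$ we build a family of $n_i$ such $i$-chains, in which no segment is used twice. The family for $i=0$ consists of all segments.

Given the $i$-chains, group them by their last point and by digit $i$ of their first point. There are at most $2sK$ groups. Sort each group by the stub at the last point, cut it into runs of $2\mu$ chains, and discard the incomplete run, if any. In each run, pair the $j$th chain with the $(j+\mu)$th for $1\le j\le\mu$. A stub occupies at most $\mu$ consecutive positions, so paired chains end in different stubs. The first chain of a pair followed by the reverse of the second is therefore an $(i+1)$-chain. We have $n_{i+1}\ge(n_i-4sK\mu)/2$, and so
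\[
2^Ln_L\ \ge\ 6s4^r-4sK\mu2^L\ =\ 2s4^r .
\]

\paragraph{Disjoint cycles.}
Since $K^L\ge2s$, every $L$-chain is a closed walk. At each junction, cancel the common initial part of the two stubs. By (a) this removes fewer than $r$ edges from each side, so the middle edge of every segment survives. What remains is a nonempty non-backtracking walk that returns to its starting point. No forest contains such a walk. Hence the edges of every $L$-chain contain a cycle.

Say that two $L$-chains \emph{conflict} if they share an edge. A chain has at most $\Lambda$ edges, so it conflicts with at most $2\Lambda(2r+1)4^r$ chains, counting itself. A maximal independent set of the conflict graph thus has size at least
\[
\frac{n_L}{2\Lambda(2r+1)4^r}\ \ge\ \frac{s}{\Lambda^2}.
\]
Extract one cycle from each chain in this set. At most one of them uses the extra edge, and we discard it. At least $s/(2\Lambda^2)$ edge-disjoint cycles of the diagram remain.

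\paragraph{The guard system.}
The gaps form a path, so each of these cycles $Z$ contains a chord. Choose one and call it $e_Z$. Let $N(x)=\{e_Z\}$ for each element $x$ of $Z$, and let $N(x)=\emptyset$ for elements on none of the cycles. Let $R$ be the set of chords that were not chosen. This is a guard system. Indeed, if $X$ meets $Z$ then $e_Z\in N(X)$. Otherwise the path $Z-e_Z$ avoids $X$ and has its chords in $R$.

We repeat the construction on the residue with the same $K$, $L$, and $r$. The counts above remain valid with $s$ replaced by the current number of chords. After $O(\Lambda^2\log s)$ rounds fewer than $2\Lambda^2$ chords are left, and for them we use the trivial system. Lemma~\ref{lem:compose} gives a complete system with $|N(x)|=O(\Lambda^2\log s)=O(4^L\log^3 s)$.

\paragraph{Parallel implementation.}
The quantities $4^r$ and $\Lambda$, the degree of the conflict graph, and the number of rounds are all $W^{O(1)}$. One processor per segment or chain can therefore generate it, copy it, or extract a cycle from it in $W^{O(1)}$ steps. Grouping and pairing are done by sorting and prefix sums. The conflict graph is built by sorting the incidences between edges and chains, and the independent set is found by~\cite{GS89}. The next diagram and the map $\psi$ are computed by prefix sums. Finally, one processor per original element follows $\psi$ through the rounds and collects its set $N(x)$. Each of these tasks takes $W^{O(1)}$ steps on $sW^{O(1)}$ processors.
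\end{proof}

\subsection{Packing the Processors into Words}

The next lemma combines the usual simulation of a PRAM by sorting with packed sorting~\cite{AH97}. It is proved in Appendix~\ref{sect:simulation}.

\begin{lemma}\label{lem:simulation}
Consider a deterministic CREW PRAM that runs for $T$ steps with $P$ processors on an input of $s'\le P$ cells. Suppose its cells and addresses have $b\ge\log(PT)$ bits. Let $z\le\min\{w,P\}$ be a power of two that is at least a sufficiently large constant times $b$. Then the word RAM can simulate the run in $O(s')+b^{O(1)}PT^2/z$ time and space. Afterward it can read any register of any processor in $O(1)$ time.
\end{lemma}

\begin{lemma}\label{lem:wide}
There is a constant $\gamma\ge1$ with the following property. If $\log w\ge\gamma\sqrt{\log 2s}$, then for any diagram with $s$ chords a complete guard system of cost $2^{O(1+\log s/\log w)}\log^3 2s$ can be built in $O(s)$ time and space.
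\end{lemma}

\begin{proof}
Let $z$ be the largest power of two that is at most $\min\{w,s\}$. We simulate the algorithm of Lemma~\ref{lem:parallel}. At its end we pad the sets $N(x)$ to a common power-of-two length and let each entry of the resulting table be held by one processor. The table stays packed, and each entry can be read in $O(1)$ time. By Lemma~\ref{lem:simulation}, the time and space are $O(s+sW^a/z)$ for an absolute constant $a\ge1$.

Put $\gamma=3a+1$. If $s$ is below a suitable constant we use the trivial system. Otherwise $\log z\ge3a\sqrt{\log 2s}$, and $z$ is large enough for Lemma~\ref{lem:simulation}. Choose
\[
L=\left\lceil\frac{3a\log 2s}{\log z}\right\rceil\ \le\ \left\lceil\sqrt{\log 2s}\,\right\rceil .
\]
Then $K\le2z^{1/(3a)}$, $2^L\le2z^{1/(3a)}$, and $\log 2s\le\log^2z=O(z^{1/(3a)})$. Hence $W^a=O(z)$, and the time and space are $O(s)$. The cost is $O(4^L\log^3s)$, where $L=O(1+\log s/\log w)$.
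\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\log w<\gamma\sqrt{\log 6M}$ then $\lambda=\Omega(\sqrt{\log n})$, and the structure at the end of Section~\ref{sect:guards} has the claimed bounds. Otherwise $\lambda=\log n/\log w$, and Lemma~\ref{lem:wide} applies to all $s\le3M$. We use Theorem~\ref{thm:reduction} with $\alpha=\beta=1$ and $c=2^{O(1+\lambda)}\log^3n$. Insertions take $O(\log n)$ time and deletions take $O(c\log^2n)=2^{O(1+\lambda)}\log^5n$ time.

For faster queries, keep a second copy of $F$ in Euler tour trees of degree $\Theta(k)$~\cite{HK99}. These answer a query in $O(\log_kn)$ time and perform a link or cut in $O(k\log_kn)$ time, in the worst case. Each update of $G$ causes at most one cut and one link.
\end{proof}

\appendix

\section{Simulating a Parallel Machine}\label{sect:simulation}

\begin{proof}[Proof of Lemma~\ref{lem:simulation}]
We work with arrays of $Y$ items, where $Y=\Theta(PT)$ is a power of two with $Y\ge z$. An item occupies a field of $\phi=\Theta(b)$ bits, where $\phi$ is a power of two, and each word holds $z/\phi$ fields. A single item can be read or written in $O(1)$ time with shifts and masks. Each of the following operations on whole arrays takes $b^{O(1)}Y/z$ time.

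\begin{description}
\item[Map.] Apply a Boolean circuit of size $b^{O(1)}$ to the corresponding items of $O(1)$ arrays. We first build, by doubling, a mask with a 1 in the lowest bit of every field. One shift and this mask extract a given bit of all the items in a word. One bitwise instruction then evaluates a gate for all of them.
\item[Shift.] Move all items by a power-of-two number of positions. This takes $O(1)$ instructions per word. With $O(\log Y)$ maps and shifts we also build the array of indices $0,\ldots,Y-1$.
\item[Sort.] Batcher's bitonic network~\cite{Bat68} has $O(\log^2Y)$ stages. In each stage the new item at position $i$ is a simple function of $i$ and of the items at positions $i$ and $i\pm2^j$, for some $j$. So a stage is two shifts and a map.
\item[Fill.] Give each item a copy of the nearest marked item to its left. This takes one shift and one map for each of the distances $1,2,4,\ldots,Y/2$.
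\end{description}

The state of a processor consists of $O(1)$ registers and forms one item. A local step of all processors is one map, since each PRAM instruction has a circuit of size $b^{O(1)}$. Shared memory is represented by a log of triples (address, time, value). The log starts with the input, which is packed in $O(s')$ time, and each step appends $P$ triples, some of them dummies.

To serve the reads of a step, sort the requests together with a copy of the log by address and time, with the requests last at each address. A fill gives each request the nearest preceding log entry. If the addresses agree, this entry holds the current value. Otherwise the cell has never been written. A second sort returns the answers to processor order.

Each of the $T$ steps uses $O(1)$ array operations, for a total of $b^{O(1)}PT^2/z$ time. The final states form a packed array in processor order.
\end{proof}

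\section{Summary of Worst Case Bounds}

\begin{table}[h]
\centering
\small
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{lllll}
{\sc Ref.} & {\sc Insert} & {\sc Delete} & {\sc Query} & {\sc Notes}\\\hline
\cite{Fre85,EGIN97} & $O(\sqrt n)$ & same & $O(1)$ & \\
\cite{KKPT16} & $O\big(\sqrt{n(\log\log n)^2/\log n}\big)$ & same & $O(1)$ & \\
\cite{KKPT16} & $O\big(\sqrt{n\log^5w/w}\big)$ & same & $O(1)$ & \\
\cite{CGLNPS20,GRST21,MP25} & $n^{o(1)}$ & same & $O(\log n)$ & \\\hline
{\bf new} & $O(\log n)$ & $2^{O(\sqrt{\log n})}$ & $O(\log n)$ & \\
{\bf new} & $O(\log n)$ & $2^{O(1+\log n/\log w)}\log^5n$ & $O(\log n)$ & \\\hline
\cite{KKM13,GKKT15} & $O(\log^4n)$ & same & $O(\log n/\log\log n)$ & Monte Carlo\\
\cite{MP25,MPY26} & $\log^{O(1)}n$ & same & $O(\log n)$ & Randomized\\\hline
\end{tabular}
\caption{\label{table:prior}Worst case upper bounds for dynamic connectivity with word size $w=\Omega(\log n)$. Rows without a note are deterministic.}
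\end{table}

\end{document}
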